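\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[colorlinks=true,linktocpage=true]{hyperref}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Char}{char}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\sh}{\mathrm{sh}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cA}{\mathscr{A}}
\newcommand{\cB}{\mathscr{B}}
\newcommand{\cC}{\mathscr{C}}
\newcommand{\cE}{\mathscr{E}}
\newcommand{\cH}{\mathscr{H}}
\newcommand{\cL}{\mathscr{L}}
\newcommand{\cO}{\mathscr{O}}
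\newcommand{\cT}{\mathscr{T}}
\newcommand{\cW}{\mathscr{W}}
\newcommand{\cX}{\mathscr{X}}
\newcommand{\cY}{\mathscr{Y}}
\newcommand{\cZ}{\mathscr{Z}}
\newcommand{\sHom}{\mathscr{H}\!\mathit{om}}
\newcommand{\sExt}{\mathscr{E}\!\mathit{xt}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Canonical integral structures in all dimensions]{Canonical integral structures on the de Rham cohomology of smooth proper varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every smooth proper variety over the fraction field of an arbitrary discrete valuation ring, we construct a canonical lattice in each de Rham cohomology group. These lattices are preserved by all algebraic correspondences. In odd degree they are self-dual for Poincar\'e duality. In even degree they are self-dual up to a defect that is killed by a uniformizer and confined to the middle Hodge piece, and we show that such a defect cannot be avoided in general. The lattices agree with those given by smooth or semistable models, and with the integral structure defined by Cais for curves with an admissible model. We also prove that the spectral sequence of Cais's complex of regular differentials degenerates without any assumption of cohomological flatness. This describes the lattice of an arbitrary curve, with its Hodge filtration, in terms of any regular model.
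\end{abstract}

\maketitle

\section{Introduction}

Let $R$ be a discrete valuation ring with uniformizer $\pi$, fraction field $K$ and residue field $k$, and let $X$ be a smooth proper $K$-scheme of pure dimension $d$. The vector spaces $H^n_{\dR}(X/K)$ carry a Hodge filtration $F^{\bullet}$, an action of algebraic correspondences, and a perfect pairing
\begin{equation}\label{poincare}
H^n_{\dR}(X/K)\times H^{2d-n}_{\dR}(X/K)\longrightarrow K .
\end{equation}
We seek $R$-lattices in these spaces which depend only on $X$, respect these structures, and agree with the evident lattices when $X$ has a good model.

For $d=n=1$ this problem was studied by Cais \cite{Cais}. He calls a normal proper model $\cC$ of a curve \emph{admissible} if it has rational singularities and is cohomologically flat over $R$. His main result \cite[Theorem 5.11]{Cais} is that, for admissible $\cC$, the module
\[
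H^1(\cC/R):=\bH^1(\cC,\cO_{\cC}\to\omega_{\cC/R})
\]
is a self-dual lattice which does not depend on $\cC$ and is preserved by pullback and trace along finite generically \'etale maps. Its graded pieces are $H^0(\cC,\omega_{\cC/R})$ and $H^1(\cC,\cO_{\cC})$. In positive residue characteristic there are curves with no admissible model \cite[Remark 3.2]{Cais}.

Our main result, Theorem \ref{main}, removes the restrictions on the reduction, on the maps, on the dimension and on the degree. For every $R$, every $X$ and every $n$ it provides a canonical lattice $\Lambda^n(X)\subseteq H^n_{\dR}(X/K)$ with the following properties.
\begin{itemize}
\item Every algebraic correspondence with integer coefficients preserves the lattices. In particular, so do pullback and trace along arbitrary morphisms.
\item For odd $n$, the pairing (\ref{poincare}) is perfect on the lattices and on all their Hodge graded pieces. For $n=2m$ it is integral, and it is perfect on all graded pieces except possibly $\gr^m$, where the cokernel is killed by $\pi$.
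\item If $X$ has a smooth or semistable model, then $\Lambda^n(X)$ is the (logarithmic) de Rham cohomology of that model modulo torsion.
\item If $X$ is a curve and $\cC$ is any model with rational singularities, for instance any regular model, then $\Lambda^1(X)=H^1(\cC/R)/\tors$.
\end{itemize}
The characteristic of $K$ is arbitrary, and $k$ need not be perfect. One cannot ask for exact self-duality in all degrees: if $\Char K\neq2$, there are rational varieties of every even dimension whose middle cohomology contains no self-dual lattice at all. Nor can one ask for closure under cup product. Both facts are proved in Proposition \ref{sharp}.

For a curve with no admissible model, it is not formal that the lattice has the expected graded pieces, because the differential $H^1(\cC,\cO_{\cC})\to H^1(\cC,\omega_{\cC/R})$ could have nonzero torsion image. We prove in Theorem \ref{degeneration} that this differential always vanishes. Thus \emph{every} smooth proper curve $C$, with any regular model $\cC$, has the self-dual integral Hodge filtration
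\begin{equation}\label{curvefil}
0\longrightarrow H^0(\cC,\omega_{\cC/R})\longrightarrow\Lambda^1(C)\longrightarrow H^1(\cC,\cO_{\cC})/\tors\longrightarrow0 .
\end{equation}

Several other functorial lattices are known. In degree one there is the Lie algebra of the Mazur--Messing canonical extension of a N\'eron model \cite[I, \S5]{MM}. It exists for every Jacobian, and Cais \cite{CaisNeron} identified it with $H^1(\cC/R)$ when $\cC$ is regular with geometrically reduced closed fiber. When $K$ is complete of mixed characteristic and $k$ is perfect, integral $p$-adic Hodge theory \cite{BMS} produces functorial lattices in all degrees. \v{C}esnavi\v{c}ius and Koshikawa \cite[\S8]{CK} identified these with the logarithmic de Rham cohomology of a semistable model, under a torsion-freeness hypothesis. More recently, Merici, R\"ulling and Saito \cite{MRS} constructed functorial lattices in the cohomology of the structure sheaf, also for open varieties, and named de Rham cohomology as a further goal. We use none of these constructions. What is new here is a single system of lattices, over any $R$, with all four properties above. We treat only proper varieties, and in dimension at least two we have no description of $\Lambda^n(X)$ in terms of one model unless the reduction is semistable.

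Here is the idea of the proof. Suppose that classes on $X$ and on $Y$ extend to some proper models. Their pairing across a subvariety $Z\subseteq X\times Y$ is a Grothendieck trace on the closure of $Z$, and so it lies in $R$, however singular the models are. We show that this remains true for logarithmic forms and for Cais's regular differentials. It follows that the module $L$ generated by all such classes under all correspondences is contained in its own dual $L^{\vee}$, and is therefore a lattice. We then enlarge $L$ functorially inside $L^{\vee}$. In odd degree, the upper half of the Hodge filtration is its own annihilator, and this singles out a self-dual lattice. In even degree we also use the ``lower middle'' of Serre \cite{Serre}, which goes back to Thompson. No resolution of singularities is needed beyond the case of surfaces. The integrality of traces of K\"ahler forms is classical \cite{ElZein,KW}, and our use of it with correspondences owes much to the work of Chatzistamatiou and R\"ulling \cite{CR11,CR15}.

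We recall cycle classes in \S\ref{sec:corr} and prove the required local estimate in \S\ref{sec:local}. The integrality statement is in \S\ref{sec:integral}, and the lattices are constructed in \S\ref{sec:lattice}. Curves are treated in \S\ref{sec:curves}. We finish in \S\ref{sec:last} with the two obstructions and two consequences.

\tableofcontents

\section{Correspondences and cycle classes}\label{sec:corr}

A \emph{variety} will mean a smooth proper $K$-scheme of pure dimension, not necessarily connected, and a \emph{curve} is a variety of dimension one. Write $H^n(X)=H^n_{\dR}(X/K)$, $H(X)=\bigoplus_nH^n(X)$ and $\langle x,y\rangle=\int_Xx\cup y$. Submodules of $H(X)$ are always graded, and a \emph{lattice} is a finitely generated $R$-submodule which spans over $K$. For an $R$-submodule $N$ we put
\[
N^{\vee}=\{x\in H(X):\langle x,N\rangle\subseteq R\}.
\]
If $N$ is a $K$-subspace, this is its annihilator $N^{\perp}$. We give $N$ the filtration $N\cap F^p$, with graded pieces $\gr^pN$. The sign conventions of duality theory do not affect any of these submodules.

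Let $d=\dim X$. By Serre duality and the five lemma, $\bH^n(X,\Omega_X^{\geq p})$ is dual to $\bH^{2d-n}(X,\Omega_X^{\leq d-p})$. Hence, whether or not the Hodge spectral sequence degenerates,
\begin{equation}\label{Fperp}
(F^pH(X))^{\perp}=F^{d+1-p}H(X).
\end{equation}

We recall the de Rham cycle class \cite{ElZein,Gros}; see also \cite[\S3]{CR11} for Hodge cohomology. Let $P$ be a variety and $Z\subseteq P$ an integral closed subscheme of codimension $c$. For locally free $\mathscr F$, the sheaves $\cH^i_Z(\mathscr F)$ vanish for $i<c$, and a section of $\cH^c_Z(\mathscr F)$ is determined by its germ at the generic point of $Z$. If $t_1,\dots,t_c$ are regular parameters of $P$ at that point, the symbol
\[
\sigma_Z=\begin{bmatrix}dt_1\wedge\dots\wedge dt_c\\ t_1,\dots,t_c\end{bmatrix}
\]
extends to a closed global section of $\cH^c_Z(\Omega^c_P)$. Up to a universal sign, its image in $H^{2c}(P)$ is $\cl(Z)$. The resulting maps $\cl:\CH^c(P)\to F^cH^{2c}(P)$ are compatible with extension of the ground field, pullback, intersection products and pushforward. (The last three compatibilities may be checked over $\overline K$.)

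A \emph{correspondence} of degree $r$ from $X$ to $Y$ is an element $\Gamma\in\CH^{d+r}(X\times Y)$. It induces maps $\Gamma_*:H^n(X)\to H^{n+2r}(Y)$, characterized by
\begin{equation}\label{action}
\langle\Gamma_*x,y\rangle=\int_{X\times Y}\cl(\Gamma)\cup(x\times y).
\end{equation}
Up to sign, composition of correspondences induces composition of maps, and the transpose induces the adjoint. By (\ref{Fperp}) and (\ref{action}), $\Gamma_*$ carries $F^p$ into $F^{p+r}$.

If $Z$ is integral of dimension $e$ and its function field $E$ is separable over $K$, we regard its dualizing sheaf $\omega_Z$ as a subsheaf of the constant sheaf $\Omega^e_{E/K}$. We write $\Tr_Z:H^e(Z,\omega_Z)\to K$ for the trace, and $\overline\Omega{}^{\bullet}_Z$ for the image of $\Omega^{\bullet}_{Z/K}$ in $\Omega^{\bullet}_{E/K}$. The following description of $\cl(Z)$ is well known.

\begin{lemma}\label{cycle}
Let $Z\subseteq P$ be integral and closed, of dimension $e$, with function field $E$.
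\begin{enumerate}
\item If $E/K$ is not separable, then $\cl(Z)=0$.
\item If $E/K$ is separable, then $\overline\Omega{}^e_Z\subseteq\omega_Z$. If $\xi\in H^{2e}(P)$ and $w\in H^e(Z,\overline\Omega{}^e_Z)$ have the same image in $\bH^{2e}(Z,\overline\Omega{}^{\bullet}_Z)$, then $\int_P\cl(Z)\cup\xi=\pm\Tr_Z(w)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In case (1), all multiplicities of the cycle $Z_{\overline K}$ are divisible by $\Char K>0$.

In case (2), cup product with $\cl(Z)$ is induced, up to sign, by
\[
\Omega_P^{\bullet}\xrightarrow{\ \sigma_Z\wedge\ }\cH^c_Z(\Omega_P^{\bullet})[c]\longrightarrow\Omega_P^{\bullet}[2c].
\]
The symbol $\sigma_Z$ is killed by the $t_i$ and the $dt_i$. So the first map kills every form whose restriction to the generic point of $Z$ is zero, and it factors through $\overline\Omega{}^{\bullet}_Z$. In degree $e$ it lands in
\[
\sHom(\cO_Z,\cH^c_Z(\Omega_P^{c+e}))=\sExt^c(\cO_Z,\Omega_P^{c+e})=\omega_Z.
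\]
On the smooth locus of $Z$ it is, up to sign, the adjunction isomorphism $\Omega^e_Z\simeq\omega_Z$. Finally, the composite $H^e(Z,\omega_Z)\to H^{c+e}(P,\Omega_P^{c+e})\to K$ is $\pm\Tr_Z$, by transitivity of traces.
\end{proof}

\begin{definition}
A \emph{stable system} is a choice of $R$-submodule $N(X)\subseteq H(X)$ for each variety $X$, such that $\Gamma_*N(X)\subseteq N(Y)$ for every correspondence $\Gamma$ from $X$ to $Y$.
\end{definition}

Sums, intersections and scalar multiples of stable systems are stable. So are their duals, by transposition. An important example is the upper half of the Hodge filtration,
\begin{equation}\label{G}
G^n(X):=F^{\lfloor n/2\rfloor+1}H^n(X),\qquad (G^{\perp})^n(X)=F^{\lceil n/2\rceil}H^n(X),
\end{equation}
where the second formula comes from (\ref{Fperp}). Thus $G\subseteq G^{\perp}$, with equality in odd degrees.

\section{The dualizing sheaf and logarithmic forms}\label{sec:local}

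In this section and the next we assume that $R$ is complete, hence excellent. A \emph{model} of a variety $X$ is a proper flat $R$-scheme with generic fiber $X$. Models exist by Nagata's theorem, and curves have regular models \cite{Lipman}.

Let $f:\cZ\to\Spec R$ be proper and flat of relative dimension $e$. Assume that $\cZ$ is integral and that its function field $E$ is separable over $K$. We use the following standard facts about $\omega_{\cZ/R}:=\cH^{-e}(f^!R)$; see \cite{Conrad,KW} and \cite[Tag 0AWE]{Stacks}. It is a coherent subsheaf of $\Omega^e_{E/K}$ which satisfies Serre's condition $(S_2)$ and whose formation commutes with \'etale localization. There is a trace map $H^e(\cZ,\omega_{\cZ/R})\to R$, which induces the trace of the generic fiber. If $\nu:\widetilde{\cZ}\to\cZ$ is the normalization, then $\nu_*\omega_{\widetilde{\cZ}/R}\subseteq\omega_{\cZ/R}$.

At a regular point, the dualizing sheaf is given by adjunction. Write the local ring as $V=A/(g_1,\dots,g_{N-e})$, where $A$ is a localization of $R[z_1,\dots,z_N]$ and the $g_i$ form a regular sequence. If $\alpha\in\Omega^e_{E/K}$ has the lift $\widetilde\alpha\in\Omega^e_{A/R}\otimes_AE$, then
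\begin{equation}\label{jacobian}
\alpha\in\omega_{V/R}\iff\widetilde\alpha\wedge dg_1\wedge\dots\wedge dg_{N-e}\in V\,dz_1\wedge\dots\wedge dz_N .
\end{equation}
In particular, $\omega_{V/R}$ contains the image of $\Omega^e_{V/R}$. We need to allow logarithmic poles, together with one factor from the dualizing sheaf of a curve.

\begin{lemma}\label{local}
Let $V$ be a discrete valuation ring, flat and essentially of finite type over $R$, with $\pi\in\fm_V$. Assume that its fraction field $E$ is separable over $K$, of transcendence degree $e$. Let $B\to V$ be a local $R$-homomorphism, where either $B=R$ and $\delta=0$, or $B$ is a local ring of a regular model of a curve and $\delta=1\leq e$. Then for all $\eta\in\omega_{B/R}$ and $u_1,\dots,u_{e-\delta}\in E^{\times}$,
\[
\eta\wedge\dlog u_1\wedge\dots\wedge\dlog u_{e-\delta}\in\omega_{V/R}.
\]
\end{lemma}

Here $\eta$ is a $\delta$-form on $B[1/\pi]$, and it is pulled back along $B[1/\pi]\to E$. This map need not be injective.

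\begin{proof}
Each $u_i$ is a unit times a power of a uniformizer $t$ of $V$, which we are free to choose. So it suffices to treat the forms
\[
\text{(a)}\ \ \eta\wedge\beta,\quad\beta\in\Omega^{e-\delta}_{V/R};\qquad\qquad
\text{(b)}\ \ \eta\wedge\dlog t\wedge\beta,\quad\beta\in\Omega^{e-\delta-1}_{V/R}.
\]
Write $B=A_0/(h_1,\dots,h_{M-\delta})$, with $A_0$ a localization of $R[y_1,\dots,y_M]$. Write $V=B'/J$, with $B'$ a local ring of $B[x_1,\dots,x_N]$. As $B'$ and $V$ are regular, any minimal generating set $g_1,\dots,g_r$ of $J$ is a regular sequence. Lift the $g_i$ to the corresponding local ring $A$ of $R[y,x]$. Then $V=A/(h,g)$ is a presentation to which (\ref{jacobian}) applies. Let $dh$, $dg$, $dy$, $dx$ denote the wedge products of the respective differentials.

By (\ref{jacobian}) for $B$, we have $\widetilde\eta\wedge dh=b\,dy$ with $b\in B$. Hence, for any $\gamma\in\Omega^{e-\delta}_{E/K}$,
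\begin{equation}\label{wedge}
\widetilde\eta\wedge\widetilde\gamma\wedge dh\wedge dg=\pm\, b\,dy\wedge\widetilde\gamma\wedge dg .
\end{equation}
For $\gamma=\beta$ the right side lies in $V\,dy\wedge dx$. This settles (a).

For (b), suppose first that some $s\in\fm_B$ maps to a uniformizer of $V$, and take $t=s$. Then $\eta\wedge ds=0$, because $\Omega^{\delta+1}_{B[1/\pi]/K}=0$, so the form (b) vanishes.

Otherwise, choose $s\in\fm_B\smallsetminus\fm_B^2$. Its image in $V$ is $ct^2$ for some $c\in V$. Lift $s$ to $A_0$ and $c,t$ to $A$. Since $B'/sB'$ is regular, $s\notin\fm_{B'}^2$. The element $s-ct^2$ of $J$ is therefore not in $\fm_{B'}J$, and we may take it to be $g_1$. Now $dy\wedge ds=0$, so
\[
dy\wedge dg_1=-t\,dy\wedge(t\,dc+2c\,dt).
\]
The factor $t$ cancels the pole of $\gamma=\dlog t\wedge\beta$ in (\ref{wedge}), and the right side again lies in $V\,dy\wedge dx$.
\end{proof}

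\section{Integral classes}\label{sec:integral}

Let $\cX$ be a model of $X$, and let $j:X\to\cX$ be the inclusion.

\begin{definition}
An \emph{integral complex} on $\cX$ is a subcomplex $\cA^{\bullet}\subseteq j_*\Omega^{\bullet}_{X/K}$ whose terms are coherent $\cO_{\cX}$-submodules, with $\cA^0=\cO_{\cX}$. It is \emph{logarithmic} if, \'etale locally on $\cX$, each $\cA^p$ is generated by forms $\dlog u_1\wedge\dots\wedge\dlog u_p$ with the $u_i$ units on the generic fiber. We write $I^n(\cA)$ for the image of $\bH^n(\cX,\cA^{\bullet})$ in $H^n(X)$.
\end{definition}

The identity $df\wedge\alpha=d(f\alpha)-f\,d\alpha$ shows that $\cA^{\bullet}$ is stable under wedge product with $df$ for $f\in\cO_{\cX}$. In particular it restricts to $\Omega^{\bullet}_{X/K}$ on $X$. Since $\cX$ is proper, $I(\cA)=\bigoplus_n I^n(\cA)$ is a lattice, isomorphic to the hypercohomology of $\cA^{\bullet}$ modulo torsion.

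\begin{example}\label{examples}
(1) For any model $\cX$, the image of $\Omega^{\bullet}_{\cX/R}$ in $j_*\Omega^{\bullet}_{X/K}$ is logarithmic, because the differentials of a local ring are generated by the differentials of its units.

(2) Call $\cX$ \emph{semistable} if, \'etale locally, it is \'etale over $R[x_0,\dots,x_d]/(x_0\cdots x_r-\pi)$ for some $r$. This includes smooth models. The logarithmic de Rham complex $\Omega^{\bullet}_{\cX/R}(\log)$ is then logarithmic in our sense. Its terms are locally free. Its top term is $\omega_{\cX/R}$, since both sheaves are invertible and they agree outside codimension two.

(3) If $\cC$ is a normal model of a curve, then $\omega^{\bullet}_{\cC/R}=(\cO_{\cC}\to\omega_{\cC/R})$ is an integral complex \cite[Proposition 5.1]{Cais}. We do not claim that it is logarithmic.
\end{example}

The next lemma is the argument of \cite[Lemma 5.4 and Proposition 5.8]{Cais}, with torsion allowed.

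\begin{lemma}\label{selfdual}
In cases \textup{(2)} and \textup{(3)} of Example \textup{\ref{examples}}, we have $I(\cA)=I(\cA)^{\vee}$.
\end{lemma}

\begin{proof}
In both cases the model $\cX$ is Cohen--Macaulay, $\cA^{\bullet}$ is closed under wedge product, and $\cA^d=\omega_{\cX/R}$. Moreover, wedge product gives isomorphisms $\cA^p\simeq\bR\sHom(\cA^{d-p},\omega_{\cX/R})$.

Put $Q=\bR\Gamma(\cX,\cA^{\bullet})$. Its top cohomology $H^{2d}(Q)$ is the cokernel of $H^d(\cX,\cA^{d-1})\to H^d(\cX,\omega_{\cX/R})$. The trace kills the image of this map, since it does so over $K$. We obtain $Q\to R[-2d]$, and hence, by cup product, a map
\[
Q\longrightarrow\bR\!\Hom_R(Q,R)[-2d].
\]
It respects the filtrations by form degree, and on graded pieces it is Grothendieck duality. So it is an isomorphism. By universal coefficients, $H^n(Q)\to\Hom_R(H^{2d-n}(Q),R)$ is surjective, which is the assertion.
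\end{proof}

\begin{definition}
A class in $H^n(X)$ is \emph{basic} if either
\begin{enumerate}
\item it lies in $I^n(\cA)$ for a logarithmic complex $\cA^{\bullet}$ on some model of $X$, or
\item $X$ is a curve, $n=1$, and it lies in $I^1(\omega^{\bullet}_{\cC/R})$ for a regular model $\cC$ of $X$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{integrality}
Let $x\in H^a(X)$ and $y\in H^b(Y)$ be basic. Then $\langle\Gamma_*x,y\rangle\in R$ for every correspondence $\Gamma$ from $X$ to $Y$.
\end{proposition}

\begin{proof}
By (\ref{action}) and Lemma \ref{cycle}(1), we may assume that $\Gamma$ is an integral subscheme $Z\subseteq X\times Y$ of dimension $e$, that $a+b=2e$, and that the function field $E$ of $Z$ is separable over $K$. Let $(\cX,\cA^{\bullet})$ and $(\cY,\cB^{\bullet})$ be models and complexes from which $x$ and $y$ come. Let $\cZ$ be the closure of $Z$ in $\cX\times_R\cY$.

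Let $\cW^p$ be the $\cO_{\cZ}$-submodule of the constant sheaf $\Omega^p_{E/K}$ generated by the restrictions of the forms $\pr_1^*\alpha\wedge\pr_2^*\beta$, for $\alpha\in\cA^i$ and $\beta\in\cB^{p-i}$. It is coherent, and it vanishes for $p>e$. The differential of a function on $\cZ$ is locally an $\cO_{\cZ}$-linear combination of differentials of functions on $\cX$ and on $\cY$. Hence $\cW^{\bullet}$ is a subcomplex. Its restriction to $Z$ is $\overline\Omega{}^{\bullet}_Z$.

The product of lifts of $x$ and $y$ is a class in $\bH^{2e}(\cZ,\cW^{\bullet})$ which extends the restriction of $x\times y$ to $Z$. The fibers of $\cZ$ over $R$ have dimension $e$, so $H^q(\cZ,\cW^p)=0$ for $q>e$. Thus our class comes from some $w\in H^e(\cZ,\cW^e)$, and Lemma \ref{cycle}(2) gives
\[
\langle\Gamma_*x,y\rangle=\pm\Tr_Z(w|_Z).
\]
The trace on $H^e(\cZ,\omega_{\cZ/R})$ takes values in $R$. It therefore suffices to prove that $\cW^e\subseteq\nu_*\omega_{\widetilde{\cZ}/R}$, where $\nu:\widetilde{\cZ}\to\cZ$ is the normalization.

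By $(S_2)$, this can be checked in each local ring $V$ of $\widetilde{\cZ}$ of dimension one. If $\pi$ is invertible in $V$, the forms in question come from $\Omega^e_{V/R}$, and (\ref{jacobian}) applies. Suppose that $\pi\in\fm_V$. We may replace $V$ by a local \'etale extension, and so assume that the logarithmic complexes among $\cA^{\bullet}$ and $\cB^{\bullet}$ pull back into the $V$-span of wedge products of forms $\dlog u$, with $u\in E^{\times}$.

At most one of the two factors in a generator of $\cW^e$ can be a section of the dualizing sheaf of a curve. Indeed, if $x$ and $y$ are both of the second kind, then $a=b=1$, so that $e=1$. Each generator is therefore a $V$-linear combination of the forms in Lemma \ref{local}, and it lies in $\omega_{V/R}$.
\end{proof}

\begin{corollary}\label{L}
Let $L(X)\subseteq H(X)$ be the $R$-submodule generated by the classes $\Gamma_*y$, where $y$ is a basic class on any variety $Y$ and $\Gamma$ is any correspondence from $Y$ to $X$. Then $L$ is a stable system of lattices, and $L\subseteq L^{\vee}$.
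\end{corollary}

\begin{proof}
Stability follows by composing correspondences. For two generators,
\[
\langle\Gamma_*y,\Gamma'_*y'\rangle=\pm\langle({}^t\Gamma'\circ\Gamma)_*y,y'\rangle\in R
\]
by Proposition \ref{integrality}. So $L\subseteq L^{\vee}$. Choose a model of $X$, and let $\cA^{\bullet}$ be as in Example \ref{examples}(1). Then
\[
I(\cA)\subseteq L(X)\subseteq L(X)^{\vee}\subseteq I(\cA)^{\vee},
\]
and the outer terms are lattices.
\end{proof}

\section{The canonical lattice}\label{sec:lattice}

We now make a stable system as nearly self-dual as possible. The sum in (\ref{Lambda}) below is Serre's lower middle of $L_1$ and $L_1^{\vee}$; compare \cite[Theorem 3.1.1]{Serre}.

\begin{proposition}\label{algebra}
Let $L$ be a stable system of lattices with $L\subseteq L^{\vee}$, and let $G$ be as in \textup{(\ref{G})}. Put
\begin{equation}\label{Lambda}
L_1=L+(G\cap L^{\vee}),\qquad\Lambda=\sum_{i\geq0}\bigl(\pi^{-i}L_1\cap\pi^iL_1^{\vee}\bigr).
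\end{equation}
Then $\Lambda$ is a stable system of lattices, and
\[
L\subseteq\Lambda\subseteq\Lambda^{\vee}\subseteq L^{\vee},\qquad\pi\Lambda^{\vee}\subseteq\Lambda .
\]
Moreover, $\gr^p\Lambda^n=\gr^p(\Lambda^{\vee})^n$ whenever $2p\neq n$. In odd degrees, $\Lambda=\Lambda^{\vee}=L_1$.
\end{proposition}

\begin{proof}
Stability is clear, since $\Lambda$ is built from stable systems by sums, intersections, scalings and duals.

Extending a basis of $G\cap L^{\vee}$ to a basis of $L^{\vee}$ shows that $(G\cap L^{\vee})^{\vee}=G^{\perp}+L$. Since $L\subseteq L^{\vee}$, it follows that
\begin{equation}\label{L1dual}
L_1^{\vee}=L^{\vee}\cap(G^{\perp}+L)=L+(G^{\perp}\cap L^{\vee}).
\end{equation}
Hence $L_1\subseteq L_1^{\vee}$, with equality in odd degrees, where $G=G^{\perp}$.

Fix $X$ and $n$. Choose a basis $(e_j)$ of $L_1^n$ and integers $a_j\geq0$ such that $(\pi^{-a_j}e_j)$ is a basis of $(L_1^{\vee})^n$. Let $(f_j)$ be the dual basis of $H^{2d-n}(X)$. Then $(\pi^{a_j}f_j)$ is a basis of $L_1^{2d-n}$, and $(f_j)$ is a basis of $(L_1^{\vee})^{2d-n}$. Evaluating (\ref{Lambda}) in these bases gives
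\[
\Lambda^n=\bigoplus_jR\,\pi^{-\lfloor a_j/2\rfloor}e_j,\qquad
\Lambda^{2d-n}=\bigoplus_jR\,\pi^{\lceil a_j/2\rceil}f_j .
\]
Thus $(\Lambda^{\vee})^n=\bigoplus_jR\,\pi^{-\lceil a_j/2\rceil}e_j$. This proves that $L_1\subseteq\Lambda\subseteq\Lambda^{\vee}\subseteq L_1^{\vee}$ and $\pi\Lambda^{\vee}\subseteq\Lambda$.

Finally, by (\ref{Lambda}) and (\ref{L1dual}), every lattice $N$ between $L_1$ and $L_1^{\vee}$ satisfies
\[
N\cap G=L^{\vee}\cap G,\qquad N+G^{\perp}=L+G^{\perp}.
\]
The first equality determines $\gr^pN^n$ for $2p>n$, and the second determines it for $2p<n$.
\end{proof}

If $R$ is complete and $k$ is separably closed, we define $\Lambda(X)$ by applying Proposition \ref{algebra} to the system $L$ of Corollary \ref{L}. No choices are involved.

From now on $R$ is arbitrary. Let $\breve R$ be the completion of a strict henselization $R^{\sh}$, let $\breve K$ be its fraction field, and define
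\[
\Lambda(X):=H(X)\cap\Lambda(X_{\breve K})\subseteq H(X)\otimes_K\breve K .
\]
By transport of structure, this does not depend on the choice of $R^{\sh}$.

\begin{lemma}\label{descent}
The module $\Lambda(X)$ is a lattice, and $\Lambda(X)\otimes_R\breve R=\Lambda(X_{\breve K})$.
\end{lemma}

\begin{proof}
Choose a lattice $N\subseteq H(X)$ and $a>0$ with $\pi^aN\otimes\breve R\subseteq\Lambda(X_{\breve K})\subseteq N\otimes\breve R$. Then $\Lambda(X_{\breve K})$ corresponds to a submodule of $(N/\pi^aN)\otimes_RR^{\sh}$. The group $\Gal(k^{\mathrm{sep}}/k)$ acts on the pair $(\breve R,X_{\breve K})$, so it preserves this submodule. Since $R^{\sh}/\pi^a$ is a union of finite \'etale Galois $R/\pi^a$-algebras, the submodule descends to $N/\pi^aN$.
\end{proof}

\begin{theorem}\label{main}
Let $R$ be any discrete valuation ring. The lattices $\Lambda^n(X)\subseteq H^n_{\dR}(X/K)$, defined for all smooth proper $K$-schemes $X$ of pure dimension $d$ and all $n$, have the following properties.
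\begin{enumerate}
\item\label{m1} For every $\Gamma\in\CH^{d+r}(X\times Y)$, we have $\Gamma_*\Lambda^n(X)\subseteq\Lambda^{n+2r}(Y)$. In particular, pullback and trace along any $K$-morphism preserve the lattices.
\item\label{m2} Cup product gives pairings
\[
\Lambda^n(X)\times\Lambda^{2d-n}(X)\to R,\qquad\gr^p\Lambda^n(X)\times\gr^{d-p}\Lambda^{2d-n}(X)\to R .
\]
The first is perfect if $n$ is odd, and the second is perfect if $2p\neq n$. In all cases $\pi\Lambda(X)^{\vee}\subseteq\Lambda(X)$.
\item\label{m3} For every model $\cX$ of $X$, the lattice $\Lambda^n(X)$ contains the image of $H^n_{\dR}(\cX/R)$. It equals this image if $\cX$ is smooth. It equals the image of $\bH^n(\cX,\Omega^{\bullet}_{\cX/R}(\log))$ if $\cX$ is semistable.
\item\label{m4} If $X$ is a curve and $\cC$ is any normal model with rational singularities, then $\Lambda^1(X)=H^1(\cC/R)/\tors$. In particular, if $X$ has an admissible model, then $\Lambda^1(X)$ is the lattice of \textup{\cite[Theorem 5.11]{Cais}}.
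\item\label{m5} The formation of $\Lambda$ commutes with every local extension $R\to R'$ of discrete valuation rings with ramification index one and separable algebraic residue extension.
\end{enumerate}
\end{theorem}

\begin{proof}
In (\ref{m5}), the rings $R$ and $R'$ have the same completed strict henselization, so the claim follows from Lemma \ref{descent}.

In (\ref{m4}), we may assume that $\cC$ is regular. Indeed, if $\rho:\cC'\to\cC$ is a resolution, then $\bR\rho_*\cO_{\cC'}=\cO_{\cC}$, and by duality $\bR\rho_*\omega_{\cC'/R}=\omega_{\cC/R}$; see \cite[Proposition 4.6]{Cais} and its proof. Hence $H^1(\cC'/R)=H^1(\cC/R)$. Regular models of curves stay regular over $\breve R$ by \cite[Lemma 2.1.1]{CES}, and semistable models stay semistable. By flat base change and Lemma \ref{descent}, we may therefore assume that $R=\breve R$ in (\ref{m1})--(\ref{m4}).

Now (\ref{m1}) and (\ref{m2}) follow from Proposition \ref{algebra}. For the graded pieces, note that $\gr^p(N^{\vee})^n$ is the $R$-dual of $\gr^{d-p}N^{2d-n}$ for any lattice $N$, by (\ref{Fperp}).

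The first assertion of (\ref{m3}) holds because the classes in question are basic. If $\cX$ is semistable and $\cA^{\bullet}=\Omega^{\bullet}_{\cX/R}(\log)$, then
\[
I(\cA)\subseteq L(X)\subseteq\Lambda(X)\subseteq L(X)^{\vee}\subseteq I(\cA)^{\vee},
\]
and the outer terms coincide by Lemma \ref{selfdual}. This proves (\ref{m3}). The same chain of inclusions in degree one, with $\cA^{\bullet}=\omega^{\bullet}_{\cC/R}$, proves (\ref{m4}).
\end{proof}

\begin{remark}
For $R=\breve R$, the odd part of $\Lambda$ has a simple characterization. Let $N$ be a stable system of lattices which contains the basic classes and is self-dual in odd degrees. In those degrees $L\subseteq N\subseteq L^{\vee}$, so the image of $N$ in $H/G$ contains that of $\Lambda$. If the two images are equal, then $N\subseteq(L+G)\cap L^{\vee}=\Lambda$, and so $N=\Lambda$ by duality. Thus, in odd degrees, $\Lambda$ is the unique such system with the smallest possible image in $H/G$.
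\end{remark}

\section{The Hodge filtration for curves}\label{sec:curves}

Cais proves that the spectral sequence of $\omega^{\bullet}_{\cC/R}$ degenerates when $\cC$ is cohomologically flat \cite[Proposition 5.7]{Cais}. In that case the differentials have torsion-free targets, so degeneration can be checked over $K$. In general $H^1(\cC,\omega_{\cC/R})$ has torsion, and we need a different argument. We transfer the question to auxiliary curves which have a section, and apply the following case of Raynaud's criterion \cite[Th\'eor\`eme 7.2.1]{Raynaud}. Write $R_n=R/\pi^n$, and use a subscript $n$ for base change to $R_n$.

\begin{proposition}[Raynaud]\label{raynaud}
Let $\cT$ be a connected regular scheme, proper and flat of relative dimension one over $R$, which has a section. Then $H^0(\cT_n,\cO_{\cT_n})=R_n$ for all $n$.
\end{proposition}

The generic fiber of $\cT$ is not required to be smooth here.

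\begin{theorem}\label{degeneration}
Let $\cC$ be any normal model of a curve $C$. Then the maps $d:H^i(\cC,\cO_{\cC})\to H^i(\cC,\omega_{\cC/R})$ vanish for $i=0,1$. Consequently there is an exact sequence
\[
0\longrightarrow H^0(\cC,\omega_{\cC/R})\longrightarrow H^1(\cC/R)\longrightarrow H^1(\cC,\cO_{\cC})\longrightarrow0 .
\]
\end{theorem}

\begin{proof}
For $i=0$, the target is torsion-free and $H^0(C,\cO_C)$ is \'etale over $K$, so $d=0$. For $i=1$, we may assume that $R$ is complete, by flat base change and \cite[Lemma 2.1.1]{CES}. Then $\cC$ is projective. Put $\omega=\omega_{\cC/R}$.

We first produce convenient generators of $H^1(\cC,\cO_{\cC})$. Choose a very ample line bundle $\cL$ with $H^1(\cC,\cL)=0$, and a section of $\cL$ which vanishes at no generic point of $\cC_k$. Its zero scheme $D$ is finite and flat over $R$, of degree $m$, say. The set $\pi H^0(\cC,\cL)$ is Zariski dense in $H^0(C,\cL)$. By Bertini's theorem we may therefore modify the section by an element of this set so that $D_K$ is \'etale. Choose an affine open $\Spec A\supseteq D$ on which $D$ has an equation $s\in A$. Since $H^1(\cC,\cO(D))=0$, the module $H^1(\cC,\cO_{\cC})$ consists of the images of the principal parts
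\[
a/s\in A[1/s]/A=H^1_D(\cC,\cO_{\cC}),\qquad a\in A .
\]

The Hilbert scheme $\mathrm{Hilb}^m_{\cC/R}$ is projective. It is smooth over $R$ along the section $[D]$, because $D$ is a relative Cartier divisor which is finite over $R$. Its tangent module along $[D]$ is $A/sA$, where $a$ corresponds to the deformation $D_{\epsilon}=\{s+\epsilon a=0\}$ over $R[\epsilon]$, with $\epsilon^2=0$. Choose \'etale coordinates vanishing along $[D]$. The coordinate axes are smooth relative curves through $[D]$, and their tangent vectors form an $R$-basis of $A/sA$. It thus suffices to prove that $dv=0$ when $v$ is the class of $a/s$ and $a$ is the tangent vector of one such axis $T$.

We may take $T$ connected. Let $\cT$ be a resolution of the closure of $T$ in the Hilbert scheme which is an isomorphism over $T$ \cite{Lipman}. Then $\cT$ satisfies the hypotheses of Proposition \ref{raynaud}. The universal family pulls back to a closed subscheme $\mathscr D\subseteq\cC\times_R\cT$ which is finite and flat over $\cT$.

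Fix $n\geq1$ and $f\in H^0(\cC_n,\cO_{\cC_n})$. The trace of $f$ from $\mathscr D_n$ to $\cT_n$ is a global function on $\cT_n$, so it is a constant in $R_n$. Restrict this constant along the tangent vector $\Spec R[\epsilon]\to\cT$. If $\tilde f\in A$ lifts $f$, we find that the coefficient of $\epsilon$ in $\Tr_{D_{\epsilon}/R[\epsilon]}(\tilde f)$ lies in $\pi^nR$.

This coefficient can be computed over $\overline K$. There $s$ is a local coordinate at each point $P$ of $D$, and $P$ deforms to the point at which $s=-\epsilon a(P)$. So the coefficient is
\[
-\sum_{P\in D(\overline K)}a(P)\frac{d\tilde f}{ds}(P)
=-\sum_{P}\Res_P\Bigl(\frac as\,d\tilde f\Bigr)
=\sum_{P}\Res_P\Bigl(\tilde f\,d\Bigl(\frac as\Bigr)\Bigr).
\]
Up to sign, the last sum is the image of $\tilde f\,d(a/s)$ under the map
\[
H^1_D(\cC,\omega)\longrightarrow H^1(\cC,\omega)\xrightarrow{\ \Tr\ }R,
\]
as one checks over $K$. The class $dv$ is the image of $d(a/s)\in H^1_D(\cC,\omega)$. Reducing modulo $\pi^n$, we conclude that the class $f\cdot dv\in H^1(\cC_n,\omega_n)$ has trace zero in $R_n$.

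This holds for every $f$. Grothendieck duality over the self-injective ring $R_n$ gives
\[
H^1(\cC_n,\omega_n)\simeq\Hom_{R_n}(H^0(\cC_n,\cO_{\cC_n}),R_n),
\]
so $dv$ maps to zero in $H^1(\cC_n,\omega_n)$. Hence $dv\in\pi^nH^1(\cC,\omega)$ for all $n$. As $H^1(\cC,\omega)$ is finitely generated, $dv=0$.
\end{proof}

We can now state the result of \cite{Cais} with no hypothesis on the curve.

\begin{corollary}
Let $C$ be any smooth proper curve over $K$, and let $\cC$ be any normal model with rational singularities. Then the Hodge filtration of $\Lambda^1(C)$ is the exact sequence \textup{(\ref{curvefil})} of free $R$-modules. This sequence is independent of $\cC$ and self-dual under cup product. It is functorial for all correspondences between curves, in particular for pullback and trace along all finite morphisms, and transposed correspondences act by adjoint maps.
\end{corollary}

\begin{proof}
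By Theorems \ref{main}(\ref{m4}) and \ref{degeneration}, $\gr^0\Lambda^1(C)=H^1(\cC,\cO_{\cC})/\tors$. By Theorem \ref{main}(\ref{m2}), $\gr^1\Lambda^1(C)$ is the dual of this lattice, which is $H^0(\cC,\omega_{\cC/R})$ by Grothendieck duality \cite[Theorem 4.4]{Cais}. The other assertions are contained in Theorem \ref{main} and (\ref{action}).
\end{proof}

\section{Obstructions and consequences}\label{sec:last}

Two natural strengthenings of Theorem \ref{main} are false.

\begin{proposition}\label{sharp}
\begin{enumerate}
\item Suppose that $\Char K\neq2$. For each $m\geq1$ there is a smooth projective rational variety $X$ of dimension $2m$ such that $H^{2m}(X)$ contains no self-dual lattice.
\item For any $R$, no stable system of lattices which agrees with Cais's lattice on curves with an admissible model is closed under cup product.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Put $K'=K(\sqrt\pi)$, and let $X$ be the blowup of $\bP^{2m}_K$ at a closed point with residue field $K'$. Then $H^{2m}(X)$ is the orthogonal sum of $K$, with the form $(a,b)\mapsto ab$, and of $K'$, with the form $(a,b)\mapsto-\Tr_{K'/K}(ab)$. The determinant is $4\pi$ modulo squares, so it has odd valuation. A self-dual lattice would have unit determinant.

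(2) Suppose that $N$ is such a system and is closed under cup product. The ring $R'=R[x]/(x^2+\pi x+\pi)$ is a ramified extension of $R$, with separable fraction field $K'$. Its different $\mathfrak D$ is a proper ideal. Let $\cE$ be an elliptic curve over $R'$, and regard its generic fiber $C$ as a curve over $K$. Then $\cE$ is an admissible model of $C$, and $\omega_{\cE/R}=\mathfrak D^{-1}\Omega^1_{\cE/R'}$. So $N^1(C)$ contains $\mathfrak D^{-1}H^0(\cE,\Omega^1_{\cE/R'})$ and maps onto $H^1(\cE,\cO_{\cE})$. Taking cup products and pushing forward along $C\to\Spec K'$ gives $\mathfrak D^{-1}\subseteq N^0(\Spec K')$. But a lattice in $K'$ which is closed under multiplication consists of integral elements, so it lies in $R'$. This is a contradiction.
\end{proof}

Since Theorem \ref{main} has no hypotheses and gives the usual answer at places of good reduction, it globalizes.

\begin{corollary}
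Let $O$ be a Dedekind domain with fraction field $K$, for example the ring of integers of a number field. Then the de Rham cohomology groups of smooth proper $K$-varieties contain canonical $O$-lattices which are preserved by all correspondences and are self-dual in odd degrees.
\end{corollary}

\begin{proof}
A variety $X$ has a smooth proper model $\cX$ over $O[1/a]$ for some $a\neq0$. By Theorem \ref{main}(\ref{m3}), at every prime not dividing $a$ the local lattice is a localization of the image of $H_{\dR}(\cX/O[1/a])$. So the local lattices are the localizations of a unique $O$-lattice. Its properties can be checked locally.
\end{proof}

Our last consequence is suggested by \cite[Theorem 2]{MRS}, which treats the action of rational maps on $H^q(X,\cO_X)$ and, in positive characteristic, requires $\dim X\leq3$. Letting a rational map act through the closure of its graph, we obtain the same conclusion in every dimension. The deduction from the existence of lattices is as in \cite{MRS}.

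\begin{corollary}
Let $X$ be smooth and proper of pure dimension $d$ over a field of characteristic $\ell>0$, and let $\Gamma\in\CH^d(X\times X)$. Then the eigenvalues of $\Gamma$ on each $H^n_{\dR}(X)$ and each $H^q(X,\Omega_X^p)$ are algebraic over $\mathbf F_{\ell}$.
\end{corollary}

\begin{proof}
We may assume that the ground field is finitely generated. A transcendental element of such a field has a pole at some discrete valuation. It therefore suffices to show that, over the fraction field of a complete discrete valuation ring, $\Gamma$ preserves a lattice in each of these spaces. For de Rham cohomology this is Corollary \ref{L}.

For Hodge cohomology, take as basic classes the images of the groups $H^q(\cX,\cA^p)$ with $\cA^{\bullet}$ logarithmic. The proofs of Lemma \ref{cycle}, Proposition \ref{integrality} and Corollary \ref{L} then apply with all differentials replaced by zero, and with Serre duality in place of (\ref{poincare}). In the proof of Proposition \ref{integrality}, the product of the two classes now lies directly in $H^e(\cZ,\cW^e)$.
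\end{proof}

\end{document}
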